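\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{tv}{Theorem (Todorcevic--Veli\v{c}kovi\'c)}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\MA}{\mathsf{MA}_{\aleph_1}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\F}{\mathcal F}
\newcommand{\res}{\mathbin{\upharpoonright}}

\begin{document}

\title[Productivity of the ccc implies $\MA$]{Productivity of the countable chain condition\\ implies Martin's axiom for $\aleph_1$ dense sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that if the square of every ccc poset is ccc, then $\MA$ holds.
Hence $\MA$, the productivity of the ccc, and the statement $\mathscr K_2$ that every ccc poset has Knaster's property are equivalent.
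The proof uses walks on countable ordinals to turn a powerfully ccc poset without precaliber $\aleph_1$ into two ccc posets whose product is not ccc.
\end{abstract}

\maketitle

\section{Introduction}

In Problem 192 of the Scottish Book \cite{Scottish}, from 1941, Knaster and Szpilrajn asked whether the countable chain condition (ccc) implies what is now called Knaster's property, and whether it is preserved by products.
Both answers are positive under $\MA$ and negative if there is a Suslin tree.
It has long been open whether either positive answer implies $\MA$; see \cite{TV,LT} and the survey \cite{Bagaria}.
This problem motivated forcing axioms relativized to a Suslin tree \cite{LT}.
Krueger \cite{Krueger} recalls both questions at the end of his paper on the axiom $\PFA(T^*)$ for a non-special Aronszajn tree, and suggests that his axiom might bear on them.
We answer both questions.

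A poset has \emph{property $\mathrm K_n$} if every uncountable subset has an uncountable subset in which any $n$ elements have a common lower bound. Knaster's property is $\mathrm K_2$.
A poset has \emph{precaliber $\aleph_1$} if every uncountable subset has an uncountable centered subset.
It is \emph{powerfully ccc} if all its finite powers are ccc.
Let $\mathscr K_n$ be the statement that every ccc poset has property $\mathrm K_n$.
The following implications are classical:
\[
\MA\ \Longrightarrow\ \cdots\ \Longrightarrow\ \mathscr K_3\ \Longrightarrow\ \mathscr K_2\ \Longrightarrow\ \text{the ccc is productive}.
\]

\subsection*{Previous results}
The first converse was proved in \cite{TV}. It is the only result beyond standard background that our proof uses.

\begin{tv}
$\MA$ holds if and only if every ccc poset has precaliber $\aleph_1$.
\end{tv}

The strongest previous result is Peng's theorem \cite{PengFrag} that $\mathscr K_3$ implies $\MA$.
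For the last two statements in the chain, only particular consequences of $\MA$ were known to follow.
For example, Todorcevic showed that productivity implies $\mathfrak b>\aleph_1$ \cite{T89} and that $\mathscr K_2$ implies that all Aronszajn trees are special \cite{T91}.
It was conjectured in \cite{TV} that $\mathscr K_2$ does not imply $\MA$; see \cite[Question 1]{PW22}.

Some nearby statements are known to be strictly weaker than $\MA$.
Peng proved this for Martin's axiom restricted to powerfully ccc posets \cite{PengDist}.
He also proved it for the Ramsey-type weakening of $\mathscr K_2$, which says that every ccc partition of $[\omega_1]^2$ has an uncountable $0$-homogeneous set \cite{PengFrag}.
The ccc is not productive in either of his models.

\subsection*{New results}

\begin{mainthm}\label{A}
The following are equivalent.
\begin{enumerate}
\item $\MA$.
\item Every ccc poset has Knaster's property.
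\item The product of any two ccc posets is ccc.
\item The square of every ccc poset is ccc.
\end{enumerate}
\end{mainthm}

By the usual passage to Stone spaces, ``poset'' can be replaced by ``compact Hausdorff space'' in (2)--(4).
Theorem~\ref{A} follows from the theorem of Todorcevic and Veli\v{c}kovi\'c and the case $n=1$ of the next result.

\begin{mainthm}\label{B}
Suppose that some powerfully ccc poset does not have precaliber $\aleph_1$.
Then for every $n\ge1$ there are posets $P_0,\dots,P_n$ of size $\aleph_1$ such that every product of $n$ of them, with repetitions allowed, is ccc, while $P_0\times\dots\times P_n$ is not.
In particular, there is a poset $P$ such that $P^n$ is ccc and $P^{n+1}$ is not.
\end{mainthm}

\subsection*{The method}
Galvin \cite{Galvin} obtained a failure of productivity from a coloring $c$ of $[\omega_1]^2$ with the following property: for every uncountable family of pairwise disjoint finite sets and every color, there are $a<b$ in the family such that $c$ takes only that color on $a\times b$.
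Such a coloring cannot be constructed in ZFC.
Peng and Wu \cite{PW18}, building on Moore \cite{Moore}, showed that it can if the size of the finite sets is bounded in advance.
But sets of bounded size cannot be repeatedly amalgamated, so they do not give ccc posets.

We replace the bound on size by a different smallness condition, \emph{thinness}, defined from a poset as in Theorem~\ref{B}.
Thin sets can be amalgamated (Lemma~\ref{ccc}).
On the other hand, every uncountable set gives rise to finite configurations that cannot be covered by a prescribed number of thin sets (Lemma~\ref{wide}).
The second fact suffices to construct a coloring with Galvin's property for all thin sets (Theorem~\ref{C}).
The coloring uses Todorcevic's walks \cite{T87} and Moore's idea \cite{Moore} of reading a coherent sequence along the lower trace of a walk.
The new ingredients are thinness and a rule for choosing among the competing instructions that are met along a walk.

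\subsection*{Conventions}
For nonempty finite sets of ordinals, $a<b$ means $\max a<\min b$.
For a set $S$ of functions, $S\res A=\{s\res A:s\in S\}$.
We fix a sequence $\langle e_\beta:\beta<\omega_1\rangle$ such that each $e_\beta:\beta\to\omega$ is injective and, for $\alpha<\beta$, the functions $e_\alpha$ and $e_\beta\res\alpha$ differ at only finitely many places.
Such \emph{coherent} sequences exist in ZFC \cite[Section 3.2]{Twalks}.
Note that $\{e_\beta\res\xi:\xi\le\beta<\omega_1\}$ is countable for every $\xi<\omega_1$.

We use one standard fact about forcing \cite[Chapter III]{Shelah}.
Let $P$ be ccc, let $\chi$ be a sufficiently large regular cardinal, and let $N\prec H(\chi)$ be countable with $P\in N$.
If $G\subseteq P$ is generic over $V$, then
\[
G\in N[G]\prec H(\chi)^{V[G]}\qquad\text{and}\qquad N[G]\cap\omega_1=N\cap\omega_1 .
\]

\section{Thin sets}\label{sec:thin}

\begin{definition}
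A \emph{Corson family} is a nonempty family $\F$ of countable subsets of $\omega_1$ that is closed under taking subsets and is compact as a subspace of $2^{\omega_1}$.
We write $\F_{\rm fin}$ for the poset of finite members of $\F$, ordered by reverse inclusion.
\end{definition}

\begin{lemma}\label{family}
Suppose that $R$ is powerfully ccc and does not have precaliber $\aleph_1$.
Then there is a Corson family $\F\supseteq[\omega_1]^{\le2}$ such that $\F_{\rm fin}$ is powerfully ccc.
\end{lemma}

\begin{proof}
Choose distinct $r_\zeta\in R$, for $\zeta<\omega_1$, with no uncountable centered subfamily.
Let $\F_0$ consist of those $A\subseteq\omega_1$ for which $\{r_\zeta:\zeta\in A\}$ is centered.
Being centered has finite character, so $\F_0$ is a Corson family. It contains all singletons.
Put $\F=\{A\cup B:A,B\in\F_0\}$.
This is a continuous image of $\F_0\times\F_0$, so it is also a Corson family, and it contains $[\omega_1]^{\le 2}$.

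For $F\in\F_{\rm fin}$, write $F=A\cup B$ with $A,B\in\F_0$.
Choose $\pi(F)\in R^2$ whose coordinates are lower bounds for $\{r_\zeta:\zeta\in A\}$ and $\{r_\zeta:\zeta\in B\}$, respectively.
If $\pi(F)$ and $\pi(F')$ are compatible, then $F\cup F'\in\F$.
Thus $(\F_{\rm fin})^j$ is ccc because $R^{2j}$ is.
\end{proof}

From here to the end of Section~\ref{sec:proof}, $\F$ is an arbitrary Corson family.

\begin{definition}
Let $S$ be a finite set of partial functions from $\omega_1$ to $\omega$.
For $m<\omega$, put
\[
Z_m(S)=\{\zeta:\text{there are $s,t\in S$, both defined at $\zeta$, with }t(\zeta)<s(\zeta)=m\}.
\]
We call $S$ \emph{thin} if $Z_m(S)\in\F$ for all $m$, and \emph{$n$-thin} if it is a union of $n$ thin sets.
For finite $a\subseteq\omega_1$, we write $Z_m(a)=Z_m(\{e_\beta:\beta\in a\})$, and we call $a$ thin or $n$-thin if $\{e_\beta:\beta\in a\}$ is.
\end{definition}

Sets with at most one element are thin.
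If $S$ is $n$-thin, then so are all subsets of $S$ and all restrictions $S\res A$.

Let $Q_\F$ be the poset of thin finite subsets of $\omega_1$, ordered by reverse inclusion.
Two conditions are compatible exactly when their union is thin.

\begin{lemma}\label{ccc}
If $[\omega_1]^{\le2}\subseteq\F$ and $\F_{\rm fin}$ is powerfully ccc, then $Q_\F$ is powerfully ccc.
\end{lemma}

\begin{proof}
We first show that for any uncountable sequence of finite sets $p_\nu\subseteq\omega_1$ there are $m^*<\omega$ and an uncountable subsequence on which, for all $\mu\ne\nu$,
\begin{align}
|Z_m(p_\mu\cup p_\nu)|&\le2 &&\text{for } m\ge m^*,\label{high}\\
Z_m(p_\mu\cup p_\nu)&=Z_m(p_\mu)\cup Z_m(p_\nu) &&\text{for } m<m^*.\label{low}
\end{align}

By coherence, we can pass to an uncountable subsequence and fix $m^*$ so that, whenever $\alpha,\beta\in p_\nu$, $\zeta<\min(\alpha,\beta)$ and $e_\alpha(\zeta)\ne e_\beta(\zeta)$, both values are less than $m^*$.
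Suppose that $\beta\in p_\nu$ and $e_\beta(\zeta)=m\ge m^*$. Then also $e_{\max p_\nu}(\zeta)=m$.
By injectivity there is at most one such $\zeta$ for given $\nu$ and $m$.
This proves \eqref{high}.

The sets $W_\nu=\bigcup_{\beta\in p_\nu}\{\zeta<\beta:e_\beta(\zeta)<m^*\}$ are finite.
Pass to an uncountable subsequence on which they form a $\Delta$-system with root $W$ and the finite set
\[
\{(\zeta,e_\beta(\zeta)):\beta\in p_\nu,\ \zeta\in W\cap\beta\}
\]
does not depend on $\nu$.
Let $m<m^*$ and $\zeta\in Z_m(p_\mu\cup p_\nu)$.
To prove \eqref{low}, we need only consider the case in which the two witnesses are $e_\alpha$ and $e_\beta$, in either order, with $\alpha\in p_\mu$ and $\beta\in p_\nu$.
Both values at $\zeta$ are less than $m^*$, so $\zeta\in W_\mu\cap W_\nu=W$.
Hence some $\beta'\in p_\mu$ satisfies $e_{\beta'}(\zeta)=e_\beta(\zeta)$, and $\zeta\in Z_m(p_\mu)$.
This proves \eqref{low}.

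Now let $\langle p^i_\nu:i<j\rangle\in(Q_\F)^j$ for $\nu<\omega_1$.
Apply the above to each coordinate in turn, obtaining integers $m^*_i$ and a single uncountable subsequence.
Since $\F_{\rm fin}$ is powerfully ccc, there are $\mu\ne\nu$ in this subsequence such that $Z_m(p^i_\mu)\cup Z_m(p^i_\nu)\in\F$ for all $i<j$ and $m<m^*_i$.
By \eqref{high} and \eqref{low}, every $p^i_\mu\cup p^i_\nu$ is thin.
\end{proof}

The next lemma is where we use that $\F$ is compact and has only countable members.

\begin{lemma}\label{wide}
Let $Y\subseteq\omega_1$ be uncountable, $\xi<\omega_1$, and $1\le k<\omega$.
There are a countable ordinal $\eta>\xi$ and a finite set $U$ of functions from $[\xi,\eta)$ to $\omega$ such that:
\begin{enumerate}
\item[(a)] each $u\in U$ equals $e_\beta\res[\xi,\eta)$ for uncountably many $\beta\in Y$;
\item[(b)] $U$ is not $k$-thin.
\end{enumerate}
\end{lemma}

\begin{proof}
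Let $T$ be the tree of functions $t$, with domain a countable ordinal, such that $t\subseteq e_\beta$ for uncountably many $\beta\in Y$.
It contains the empty function.
The $e_\beta$ have only countably many restrictions to each countable ordinal, so every node of $T$ has extensions in $T$ at all higher levels.
Moreover, every node has two incomparable extensions in $T$, since otherwise the union of its extensions would be an injection from $\omega_1$ to $\omega$.
Therefore every node has $k+1$ distinct extensions at some common level.

For each $\nu\in[\xi,\omega_1)$, choose distinct $t^\nu_0,\dots,t^\nu_k\in T$ that have the same domain $\eta_\nu>\nu$ and agree below $\nu$.
Let $D_\nu\subseteq[\nu,\eta_\nu)$ be the set of places at which they do not all agree.
It is finite by coherence.
Choose $m^*<\omega$ and an uncountable $J\subseteq[\xi,\omega_1)$ such that the sets $D_\nu$, for $\nu\in J$, are pairwise disjoint, and
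\[
t^\nu_i(\zeta)<m^*\qquad\text{for all $\nu\in J$, $i\le k$ and $\zeta\in D_\nu$}.
\]

For $\nu\in J$, the tuples in $\F^{km^*}$ whose union meets $D_\nu$ form a closed subset of the compact space $\F^{km^*}$.
These closed sets have empty intersection, since the union of each tuple is countable.
So there is a nonempty finite $J_0\subseteq J$ such that
\begin{equation}\label{nohit}
\text{no union of $km^*$ members of $\F$ meets $D_\nu$ for every $\nu\in J_0$.}
\end{equation}

Let $\eta=\max\{\eta_\nu:\nu\in J_0\}$.
For $\nu\in J_0$ and $i\le k$, extend $t^\nu_i$ to a node of $T$ with domain $\eta$, and let $u^\nu_i$ be the restriction of that node to $[\xi,\eta)$.
Let $U$ be the set of all these $u^\nu_i$. Then (a) holds.

Suppose that $U=\bigcup_{j<k}U_j$ with each $U_j$ thin.
For each $\nu\in J_0$, two of the $k+1$ functions $u^\nu_0,\dots,u^\nu_k$ lie in the same $U_j$.
They differ at some $\zeta\in D_\nu$, and then $\zeta\in Z_m(U_j)$ for some $m<m^*$.
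Thus $\bigcup_{j<k}\bigcup_{m<m^*}Z_m(U_j)$ meets $D_\nu$ for every $\nu\in J_0$, contrary to \eqref{nohit}.
\end{proof}

We also need a familiar consequence of the injectivity of the $e_\alpha$.
It does not involve $\F$, and we shall apply it in a ccc forcing extension.

\begin{lemma}\label{large}
Let $X\subseteq\omega_1$ be uncountable, and for $\gamma\in X$ let $a_\gamma\subseteq\omega_1\setminus\gamma$ be finite.
There is $\theta<\omega_1$ such that, for all finite $E\subseteq\omega_1\setminus\theta$ and all $M<\omega$, there is $M'<\omega$ for which the following set is uncountable:
\[
\{\gamma\in X: E\subseteq\gamma,\text{ and }M\le e_\alpha(\zeta)<M'\text{ for all }\alpha\in a_\gamma,\ \zeta\in E\}.
\]
\end{lemma}

\begin{proof}
By the pigeonhole principle, it suffices to prove this without the upper bound $M'$.
Suppose that every $\theta$ has a counterexample $(E_\theta,M_\theta)$.
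Some $M$ equals $M_\theta$ for uncountably many $\theta$.
Among these, choose $\theta_i$, for $i<\omega$, so that the sets $E_{\theta_i}$ are pairwise disjoint.
All but countably many $\gamma\in X$ lie above all these sets and have the property that, for every $i$, there are $\alpha\in a_\gamma$ and $\zeta\in E_{\theta_i}$ with $e_\alpha(\zeta)<M$.
But for a fixed $\gamma$, injectivity allows at most $M|a_\gamma|$ such ordinals $\zeta$. This is a contradiction.
\end{proof}

\section{The coloring}\label{sec:coloring}

\begin{mainthm}\label{C}
Let $\F$ be a Corson family and $1\le n<\omega$.
There is a coloring $c:[\omega_1]^2\to\omega$ with the following property.
Suppose that
\begin{itemize}
\item $Q$ is a powerfully ccc poset and $q_\nu\in Q$ for $\nu<\omega_1$;
\item $a_\nu$, for $\nu<\omega_1$, are pairwise disjoint nonempty $n$-thin finite subsets of $\omega_1$;
\item $\varepsilon<\omega$.
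\end{itemize}
Then there are $\mu,\nu<\omega_1$ such that $a_\mu<a_\nu$, the conditions $q_\mu$ and $q_\nu$ are compatible, and $c(\alpha,\beta)=\varepsilon$ for all $\alpha\in a_\mu$ and $\beta\in a_\nu$.
\end{mainthm}

We define $c$ in this section and verify its property in the next.

\subsection*{Walks}
For each nonzero limit $\gamma<\omega_1$, fix a cofinal set $C_\gamma\subseteq\gamma$ of order type $\omega$ with $0\in C_\gamma$.
For every $\gamma<\omega_1$, put $C_{\gamma+1}=\{0,\gamma\}$.
For $0<\alpha<\beta<\omega_1$, the \emph{walk from $\beta$ to $\alpha$} is the sequence
\[
\beta=\beta_0>\beta_1>\dots>\beta_r=\alpha,\qquad \beta_{l+1}=\min(C_{\beta_l}\setminus\alpha).
\]
For $l<r$, the set $C_{\beta_l}\cap\alpha$ is finite and nonempty. Put
\[
w_l=|C_{\beta_l}\cap\alpha|,\qquad \lambda_l=\max\bigcup_{j\le l}(C_{\beta_j}\cap\alpha).
\]
We call $w_l$ the \emph{weight} of the node $\beta_l$ and $\lambda_l$ its \emph{exit position}.
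If $0<l<r$, we call $\lambda_{l-1}$ its \emph{entry position}.
Thus $\lambda_0\le\dots\le\lambda_{r-1}<\alpha$. Write $\lambda(\alpha,\beta)=\lambda_{r-1}$.

We use the following standard property of walks.

\begin{itemize}
\item[(W)] Suppose that $\lambda(\delta,\beta)<\alpha<\delta<\beta$.
Then the walk from $\beta$ to $\alpha$ is the walk from $\beta$ to $\delta$ followed by the walk from $\delta$ to $\alpha$.
Its nodes above $\delta$ have the same weights and positions as in the walk from $\beta$ to $\delta$, and the entry position of $\delta$ is $\lambda(\delta,\beta)$.
\end{itemize}
Indeed, $C_\gamma\cap\alpha=C_\gamma\cap\delta$ for every node $\gamma>\delta$ of the walk from $\beta$ to $\delta$.

A node $\beta_l$ of the walk from $\beta$ to $\alpha$ is \emph{marked} if $0<l<r$ and
\[
e_\alpha(\lambda_{l-1})<w_l .
\]
In words, the value of $e_\alpha$ at its entry position is less than its weight.

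\subsection*{Instructions}
An \emph{instruction} is a triple $(\xi,S,\varepsilon)$ in which $\xi<\omega_1$, $\varepsilon<\omega$, and $S$ is a finite $n$-thin set of functions from $\xi$ to $\omega$, each differing from $e_\xi$ at only finitely many places.
Its \emph{level} is $\xi$ and its \emph{color} is $\varepsilon$.
There are countably many instructions of each level $\xi$. Enumerate them as $\langle I_\xi(j):j<\omega\rangle$.
Fix also a function $h:\omega_1\to\omega$ such that $h^{-1}\{j\}$ is stationary for every $j<\omega$.

Suppose that the marked nodes of the walk from $\beta$ to $\alpha$ are $\beta_{l_0}>\dots>\beta_{l_t}$.
Define the list
\[
L(\alpha,\beta)=\bigl\langle I_{\lambda_{l_s}}\bigl(h(\beta_{l_{s+1}})\bigr):s<t\bigr\rangle .
\]
Thus one instruction is attached to each marked node except the last.
Its level is the exit position of that node, and its index is the value of $h$ at the \emph{next} marked node.
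The list is empty if there are fewer than two marked nodes.
The levels along the list are nondecreasing and less than $\alpha$.

\subsection*{Choosing an instruction}
For $\xi'\le\xi\le\beta$, say that an instruction $(\xi,S,\varepsilon)$ \emph{survives at $\xi'$ for $\beta$} if
\[
e_\beta\res[\xi',\xi)\ \in\ S\res[\xi',\xi).
\]

Suppose that $L(\alpha,\beta)$ is nonempty.
Scan it from its last term to its first, keeping one instruction, the \emph{leader}, at each moment.
Initially the leader is the last term.
On reaching an earlier term, of level $\xi'$, keep the current leader if it survives at $\xi'$ for $\beta$.
Otherwise replace it by the term just reached.
Define $c(\alpha,\beta)$ to be the color of the leader at the end of the scan.
If $\alpha=0$ or $L(\alpha,\beta)$ is empty, put $c(\alpha,\beta)=0$.

\section{Proof of Theorem~\ref{C}}\label{sec:proof}

The plan is to find one lower set $a$ and finitely many candidates $b$ for the upper set, such that all the lists $L(\alpha,\beta)$ with $\alpha\in a$ and $\beta\in b$ contain one particular instruction $I$ of the desired color.
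Once $I$ is the leader, it will stay the leader.
We do not control the leader that arrives at $I$, but it will depend only on $\alpha$.
So there are at most $|a|$ such leaders, and each survives for only an $n$-thin set of candidates.
Lemma~\ref{wide} then provides a candidate for which none survives.

Fix $Q$, the conditions $q_\nu$, the sets $a_\nu$, and $\varepsilon$.
Passing to a subsequence and reindexing, assume that all the $a_\gamma$ have the same size $k$ and that $\gamma<\min a_\gamma$ for every $\gamma<\omega_1$.

\subsection*{Step 1: pressing down}
By coherence and the pressing down lemma, there are a stationary set $\Gamma_0$ of nonzero limit ordinals, an ordinal $\sigma<\min\Gamma_0$, a finite set $\Lambda\subseteq\sigma$, and $m_0<\omega$ such that for all $\gamma\in\Gamma_0$:
\begin{gather}
\text{the functions $e_\beta$, for $\beta\in a_\gamma$, agree on $[\sigma,\gamma)$};\label{agree}\\
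\{\lambda(\gamma,\beta):\beta\in a_\gamma\}=\Lambda;\label{Lam}\\
e_\alpha(\zeta)<m_0\quad\text{for all $\alpha\in a_\gamma$ and $\zeta\in\Lambda$}.\label{small}
\end{gather}

\subsection*{Step 2: a supply of lower sets}
Fix a sufficiently large regular $\chi$ and a countable $N_0\prec H(\chi)$ that contains $Q$, $\Gamma_0$, and the sequences $\langle q_\gamma\rangle$, $\langle a_\gamma\rangle$ and $\langle e_\beta\rangle$.
Put $\theta_0=N_0\cap\omega_1$. Then $\sigma<\theta_0$.

There is $\gamma^*\in\Gamma_0\setminus\theta_0$ for which the set
\[
\Gamma_1=\{\gamma\in\Gamma_0:q_\gamma\text{ is compatible with }q_{\gamma^*}\}
\]
is stationary.
Otherwise, since a countable union of nonstationary sets is nonstationary, we could recursively choose $\omega_1$ elements of $\Gamma_0\setminus\theta_0$ with pairwise incompatible conditions.
Fix such a $\gamma^*$.

\begin{claim}
Let $N\prec H(\chi)$ be countable with $N_0\subseteq N$, and let $\delta=N\cap\omega_1$.
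Let $F\subseteq\Gamma_1$ be finite and nonempty, let $E\subseteq[\theta_0,\delta)$ be finite, and let $M<\omega$.
Then there is $M'<\omega$ such that cofinally many $\gamma<\delta$ belong to $\Gamma_0$ and satisfy:
\begin{enumerate}
\item[(i)] $q_\gamma$ is compatible with $q_\nu$ for each $\nu\in F$;
\item[(ii)] $E\subseteq\gamma$, and $M\le e_\alpha(\zeta)<M'$ for all $\alpha\in a_\gamma$ and $\zeta\in E$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $F=\{\nu_i:i<f\}$, and choose $q'_i\le q_{\nu_i},q_{\gamma^*}$ for each $i<f$.
The poset $Q^f$ is ccc and belongs to $N_0$.
Let $G\subseteq Q^f$ be generic over $V$ with $\langle q'_i:i<f\rangle\in G$. In $V[G]$, put
\[
X=\{\gamma\in\Gamma_0:\langle q_\gamma,\dots,q_\gamma\rangle\in G\}.
\]
Every $\gamma\in X$ satisfies (i).
We have $X\in N_0[G]$ and $\gamma^*\in X$, while $\gamma^*\ge\theta_0=N_0[G]\cap\omega_1$.
Hence $X$ is uncountable.

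Apply Lemma~\ref{large} to $X$ in $V[G]$.
By the elementarity of $N_0[G]$, its conclusion holds for some $\theta<\theta_0$.
Therefore, for some $M'$, the set of $\gamma\in X$ that satisfy (ii) is uncountable.
This set belongs to $N[G]$, because $X$ and $E$ do.
So its intersection with $\delta=N[G]\cap\omega_1$ is cofinal in $\delta$.
The conclusion of the claim is absolute between $V[G]$ and $V$, so it holds in $V$.
\end{proof}

\subsection*{Step 3: the instruction}
For each $\gamma\in\Gamma_1$ above $\theta_0$, choose a finite initial segment of $C_\gamma$ that has at least $m_0$ elements and has maximum at least $\theta_0$.
By pressing down, this segment is a fixed set $d_0$ for all $\gamma$ in some stationary $\Gamma'\subseteq\Gamma_1$.

Let $C_\gamma(0)<C_\gamma(1)<\cdots$ enumerate $C_\gamma$.
There is a least $i$ for which $\{C_\gamma(i):\gamma\in\Gamma'\}$ is uncountable, since otherwise $\Gamma'$ would be bounded.
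Clearly $i\ge|d_0|$.
By minimality, the first $i$ elements of $C_\gamma$ take only countably many values as $\gamma$ ranges over $\Gamma'$.
We can therefore find an uncountable $\Gamma_2\subseteq\Gamma'$ and a finite set $d\supseteq d_0$ such that $d$ is an initial segment of $C_\gamma$ for every $\gamma\in\Gamma_2$ and
\begin{equation}\label{inj}
\gamma\mapsto\min(C_\gamma\setminus d)\text{ is injective on }\Gamma_2 .
\end{equation}
Put $\xi=\max d$. Then $|d|\ge m_0$ and $\xi\ge\theta_0>\sigma$.

Shrinking $\Gamma_2$ to an uncountable subset, assume that
\[
S=\{e_\beta\res\xi:\beta\in a_\gamma\}
\]
does not depend on $\gamma\in\Gamma_2$.
The set $S$ is $n$-thin because each $a_\gamma$ is.
So $I=(\xi,S,\varepsilon)$ is an instruction. Fix $j$ with $I=I_\xi(j)$.

\subsection*{Step 4: the candidates for the upper set}
Apply Lemma~\ref{wide} to the set $\{\min a_\gamma:\gamma\in\Gamma_2\}$, the ordinal $\xi$, and the integer $kn$.
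This gives $\eta>\xi$ and a finite set $U$ that is not $kn$-thin.

Since $h^{-1}\{j\}$ is stationary, there is a countable $N\prec H(\chi)$ with $N_0\subseteq N$ such that $\delta=N\cap\omega_1$ satisfies $\delta>\eta$ and $h(\delta)=j$.
For each $u\in U$, use Lemma~\ref{wide}(a) and \eqref{inj} to choose $\gamma_u\in\Gamma_2$ such that, writing $b_u=a_{\gamma_u}$,
\[
\min(C_{\gamma_u}\setminus d)>\delta\qquad\text{and}\qquad e_{\min b_u}\res[\xi,\eta)=u .
\]
Then $\gamma_u>\delta$ and $C_{\gamma_u}\cap\delta=d$.
By the definition of $S$ and by \eqref{agree},
\begin{equation}\label{restr}
e_\beta\res\xi\in S\quad\text{and}\quad e_\beta\res[\xi,\eta)=u\qquad\text{for all }\beta\in b_u .
\end{equation}
Put $B=\bigcup_{u\in U}b_u$.

Let $\beta\in b_u$. By \eqref{Lam}, $\lambda(\gamma_u,\beta)<\sigma<\xi<\delta$.
So by (W), the walk from $\beta$ to $\delta$ passes through $\gamma_u$, and in this walk
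\begin{equation}\label{marker}
\text{$\gamma_u$ has entry position in $\Lambda$, weight $|d|$, and exit position $\xi$.}
\end{equation}

Consider the finitely many walks from elements of $B$ to $\delta$.
Let $M$ be the largest weight that occurs in them, and let $E$ be the set of all exit positions $\ge\xi$ that occur in them.
Then $E$ is a finite subset of $[\theta_0,\delta)$.
Since positions are nondecreasing, \eqref{marker} shows that for $\beta\in b_u$ the set $E$ contains $\lambda(\delta,\beta)$ and the entry position of every node strictly between $\gamma_u$ and $\delta$.

By coherence, choose $\eta'<\delta$ above $\eta$ and above every element of $E$ such that
\begin{equation}\label{tail}
e_\beta\res[\eta',\delta)=e_\delta\res[\eta',\delta)\qquad\text{for all }\beta\in B .
\end{equation}

\subsection*{Step 5: the lower set}
Apply the Claim to $N$, $F=\{\gamma_u:u\in U\}$, $E$ and $M$, obtaining $M'$.
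Choose $\mu\in\Gamma_0\cap\delta$ that satisfies (i) and (ii) and is so large that
\begin{equation}\label{close}
|C_\delta\cap\mu|\ge M'\qquad\text{and}\qquad\max(C_\delta\cap\mu)\ge\eta' .
\end{equation}
Since $\mu\in N$, the finite set $a_\mu$ is contained in $N$.
Thus $\eta'<\mu<\alpha<\delta$ for every $\alpha\in a_\mu$.
In particular $a_\mu<b_u$ for all $u\in U$, and by (i), $q_\mu$ is compatible with each $q_{\gamma_u}$.
It remains to find $u\in U$ such that $c$ has constant value $\varepsilon$ on $a_\mu\times b_u$.

\subsection*{Step 6: computing the lists}
Let $\alpha\in a_\mu$, $u\in U$ and $\beta\in b_u$.
As $\lambda(\delta,\beta)<\eta'<\alpha$, property (W) applies to $\alpha<\delta<\beta$.
So the walk from $\beta$ to $\alpha$ passes through $\gamma_u$ and then through $\delta$, and \eqref{marker} holds for it too.
We make four observations about this walk.
\begin{enumerate}
\item[(a)] \emph{The node $\gamma_u$ is marked.}
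Its entry position $\zeta$ is in $\Lambda$, so $e_\alpha(\zeta)<m_0\le|d|$ by \eqref{small}.

\item[(b)] \emph{No node strictly between $\gamma_u$ and $\delta$ is marked.}
Such a node has weight at most $M$. Its entry position $\zeta$ is in $E$, so $e_\alpha(\zeta)\ge M$ by (ii).

\item[(c)] \emph{The node $\delta$ is marked.}
Its entry position $\zeta=\lambda(\delta,\beta)$ is in $E$, so $e_\alpha(\zeta)<M'\le|C_\delta\cap\alpha|$ by (ii) and \eqref{close}.

\item[(d)] \emph{The exit position of $\delta$ is $\max(C_\delta\cap\alpha)$, which is at least $\eta'$.}
This follows from \eqref{close}, since $\lambda(\delta,\beta)<\eta'$.
Consequently the nodes strictly between $\delta$ and $\alpha$ have the same weights, positions and marks as in the walk from $\delta$ to $\alpha$.
\end{enumerate}

By (a)--(c) and \eqref{marker}, the instruction attached to $\gamma_u$ is $I_\xi(h(\delta))=I$.
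By (c) and (d), the part of the list after this term does not depend on $u$ or $\beta$.
Thus
\[
L(\alpha,\beta)=L'_{\alpha,\beta}{}^\frown\langle I\rangle^\frown L_\alpha ,
\]
where the levels in $L'_{\alpha,\beta}$ are at most $\xi$, and $L_\alpha$ depends only on $\alpha$ and has all its levels in $[\eta',\alpha)$.

\subsection*{Step 7: choosing the upper set}
Let $\alpha\in a_\mu$, and suppose that $L_\alpha$ is nonempty.
The survival tests made while scanning $L_\alpha$ use only $e_\beta\res[\eta',\alpha)$.
By \eqref{tail}, this function is the same for all $\beta\in B$.
So the leader after $L_\alpha$ has been scanned is an instruction $(\xi_\alpha,S_\alpha,\varepsilon_\alpha)$ that does not depend on $\beta\in B$.
Here $\xi_\alpha\ge\eta'>\eta$. Put
\[
V_\alpha=S_\alpha\res[\xi,\eta).
\]
If $L_\alpha$ is empty, put $V_\alpha=\emptyset$.
In both cases $V_\alpha$ is $n$-thin.
Since $|a_\mu|=k$ and $U$ is not $kn$-thin, we can choose
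\[
u\in U\setminus\bigcup_{\alpha\in a_\mu}V_\alpha .
\]

Let $\alpha\in a_\mu$ and $\beta\in b_u$, and consider the scan of $L(\alpha,\beta)$.
If $L_\alpha$ is empty, then $I$ is the initial leader.
Otherwise the leader that arrives at $I$ is $(\xi_\alpha,S_\alpha,\varepsilon_\alpha)$.
If it survived at $\xi$ for $\beta$, then restricting to $[\xi,\eta)$ and using \eqref{restr} would give $u\in V_\alpha$.
So it does not survive, and $I$ becomes the leader.

By \eqref{restr}, $e_\beta\res\xi\in S$.
Hence $I$ survives at every $\xi'\le\xi$ for $\beta$, and it remains the leader until the end of the scan.
Therefore $c(\alpha,\beta)=\varepsilon$.
The indices $\mu$ and $\nu=\gamma_u$ are as required, and Theorem~\ref{C} is proved.
\qed

\section{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\F$ from Lemma~\ref{family}. By Lemma~\ref{ccc}, $Q_\F$ is powerfully ccc.
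Take the coloring given by Theorem~\ref{C} for $\F$ and $n$, and replace all its values above $n$ by $n$.
The resulting coloring $c:[\omega_1]^2\to n+1$ still satisfies the conclusion of Theorem~\ref{C} for every $\varepsilon\le n$.
For $i\le n$, let
\[
P_i=\{p\in Q_\F:c(\alpha,\beta)\ne i\text{ for all }\alpha<\beta\text{ in }p\},
\]
ordered by reverse inclusion.
Each $P_i$ contains all singletons, and so has size $\aleph_1$.

The conditions $\langle\{\alpha\},\dots,\{\alpha\}\rangle$, for $\alpha<\omega_1$, form an antichain in $P_0\times\dots\times P_n$.
Indeed, those indexed by $\alpha<\beta$ are incompatible in the coordinate $c(\alpha,\beta)$.

Now let $i_0,\dots,i_{n-1}\le n$, and choose $\varepsilon\le n$ different from all of them.
Let $q_\nu=\langle p^j_\nu:j<n\rangle$, for $\nu<\omega_1$, be distinct elements of $\prod_{j<n}P_{i_j}$.
Passing to a subsequence, assume that the sets $\bigcup_{j<n}p^j_\nu$ form a $\Delta$-system with root $r$ and that each $p^j_\nu\cap r$ is independent of $\nu$.
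The sets
\[
a_\nu=\bigcup_{j<n}(p^j_\nu\setminus r)
\]
are pairwise disjoint and $n$-thin.
At most one of them is empty, and we discard its index.

Apply Theorem~\ref{C} with $Q=(Q_\F)^n$.
We obtain $\mu\ne\nu$ such that every $p^j_\mu\cup p^j_\nu$ is thin and $c$ has constant value $\varepsilon$ on $a_\mu\times a_\nu$.
A pair from $p^j_\mu\cup p^j_\nu$ either lies within one of these two sets or has one element in $a_\mu$ and the other in $a_\nu$.
In neither case is its color $i_j$.
So $p^j_\mu\cup p^j_\nu\in P_{i_j}$ for all $j<n$, and $\prod_{j<n}P_{i_j}$ is ccc.

Finally, let $P$ be the disjoint sum of $P_0,\dots,P_n$.
Then $P^n$ is a finite disjoint sum of ccc posets, while $P_0\times\dots\times P_n$ is one of the summands of $P^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are classical; see \cite{Bagaria}.
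Assume (4).
If $R$ is ccc, then by induction $R^{2^j}$ is ccc for every $j$, so $R$ is powerfully ccc.
If $R$ did not have precaliber $\aleph_1$, Theorem~\ref{B} with $n=1$ would give a ccc poset whose square is not ccc.
Thus every ccc poset has precaliber $\aleph_1$, and $\MA$ follows from the theorem of Todorcevic and Veli\v{c}kovi\'c.
\end{proof}

\section{Consequences}

By Theorem~\ref{A}, every consequence of $\MA$ follows from productivity. For example:

\begin{corollary}
If the ccc is productive, then $2^{\aleph_0}=2^{\aleph_1}$, $\mathfrak p>\aleph_1$, the union of $\aleph_1$ Lebesgue null sets is null, and every Aronszajn tree is special.
\end{corollary}

The theorem also settles the status of productivity under the relativized forcing axioms mentioned in the introduction.

\begin{corollary}
There is a ccc poset whose square is not ccc, and hence $\mathscr K_2$ fails,
\begin{enumerate}
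\item in every model of Krueger's axiom $\PFA(T^*)$;
\item in every forcing extension by a Suslin tree, and in particular in every model of $\PFA(S)[S]$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $T^*$ is a non-special Aronszajn tree \cite{Krueger}.
In the second case $\mathfrak t=\aleph_1$ \cite{Farah}; see also \cite{PW22}.
In both cases $\MA$ fails, so Theorem~\ref{A} applies.
\end{proof}

The second part answers negatively the question, raised in \cite{PW22}, of whether $\PFA(S)[S]$ implies $\mathscr K_2$.

\begin{thebibliography}{99}

\bibitem{Bagaria} J.~Bagaria, \emph{The relative strengths of fragments of Martin's axiom}, Ann. Pure Appl. Logic 175 (2024), 103330.

\bibitem{Farah} I.~Farah, \emph{OCA and towers in $\mathcal P(\mathbb N)/\mathrm{fin}$}, Comment. Math. Univ. Carolin. 37 (1996), 861--866.

\bibitem{Galvin} F.~Galvin, \emph{Chain conditions and products}, Fund. Math. 108 (1980), 33--48.

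\bibitem{Krueger} J.~Krueger, \emph{A forcing axiom for a non-special Aronszajn tree}, Ann. Pure Appl. Logic 171 (2020); arXiv:1805.08164.

\bibitem{LT} P.~Larson and S.~Todorcevic, \emph{Chain conditions in maximal models}, Fund. Math. 168 (2001), 77--104.

\bibitem{Scottish} R.~D.~Mauldin (ed.), \emph{The Scottish Book}, Birkh\"auser, 1981.

\bibitem{Moore} J.~T.~Moore, \emph{A solution to the L space problem}, J. Amer. Math. Soc. 19 (2006), 717--736.

\bibitem{PengDist} Y.~Peng, \emph{Distinguishing Martin's axiom from its restrictions}, arXiv:2406.13108.

\bibitem{PengFrag} Y.~Peng, \emph{Fragments of Martin's axiom}, arXiv:2510.21496.

\bibitem{PW18} Y.~Peng and L.~Wu, \emph{A Lindel\"of group with non-Lindel\"of square}, Adv. Math. 325 (2018), 215--242.

\bibitem{PW22} Y.~Peng and L.~Wu, \emph{$\mathrm{MA}_{\omega_1}(S)[S]$ does not imply $\mathcal K_2$}, arXiv:2208.14896.

\bibitem{Shelah} S.~Shelah, \emph{Proper and Improper Forcing}, 2nd ed., Springer, 1998.

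\bibitem{T87} S.~Todorcevic, \emph{Partitioning pairs of countable ordinals}, Acta Math. 159 (1987), 261--294.

\bibitem{T89} S.~Todorcevic, \emph{Partition Problems in Topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{T91} S.~Todorcevic, \emph{Remarks on Martin's axiom and the continuum hypothesis}, Canad. J. Math. 43 (1991), 832--851.

\bibitem{Twalks} S.~Todorcevic, \emph{Walks on Ordinals and Their Characteristics}, Progr. Math. 263, Birkh\"auser, 2007.

\bibitem{TV} S.~Todorcevic and B.~Veli\v{c}kovi\'c, \emph{Martin's axiom and partitions}, Compositio Math. 63 (1987), 391--408.

\end{thebibliography}

\end{document}
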